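\documentclass[10pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem*{cor*}{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rmk}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\LE}{\mathbb L}
\newcommand{\eps}{\varepsilon}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\cU}{\mathcal U}
\newcommand{\bt}{\mathbf t}
\newcommand{\fm}{\mathfrak m}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\im}{Im}

\title{\bf Subanalytic Geometry and Hamiltonian stability\\ near arbitrary singularities}
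\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\section*{Abstract}

KAM and Nekhoroshev theory are formulated in action-angle variables, and these break down on the singular leaves of an integrable system. We prove that both theories hold, with power-law estimates, for real-analytic integrable systems with compact leaves and no assumption on the singularities. Under R\"ussmann's condition, an analytic perturbation of size $\eps$ leaves a set of measure at most $\eps^c$ outside of the invariant tori. Moreover, every orbit starting at distance at least $\eps^b$ from the singular and the non-steep leaves is stable over an exponentially long time. For a generic Hamiltonian with given first integrals, only the singular leaves have to be avoided. The main tool is a \L ojasiewicz inequality for functions built from subanalytic functions and logarithms, which we obtain by truncating transseries.

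\section{Introduction}

\subsection{Integrable systems and their singularities}

A Hamiltonian $H_0$ on a symplectic manifold $M$ of dimension $2n$ is integrable if it has $n$ first integrals $F=(F_1,\dots,F_n)$ which commute and are independent almost everywhere. The connected components of the fibres of $F$ are called \emph{leaves}. By the Liouville--Arnol'd Theorem, a compact leaf without critical points of $F$ is a torus. Around it one has action-angle variables $(I,\vartheta)$, in which $H_0=h(I)$.

The remaining leaves are singular. They contain the equilibria and the separatrices, and they are always present when $M$ is compact. Non-degenerate singular points have local normal forms. Degenerate ones, which appear for instance whenever a family of periodic orbits changes its type, have no general classification.

\subsection{Stability near the singular leaves}

Consider an analytic perturbation $H=H_0+f$ of size $\eps$. On a fixed compact family of regular leaves, the situation is well understood. If $h$ is non-degenerate in Kolmogorov's sense, the invariant tori of $H$ leave out a set of measure $O(\sqrt\eps)$ \cite{Nei81,Po82}. Most tori persist also under R\"ussmann's condition \cite{Ru}, which is the weakest possible one \cite{Sev}. If $h$ is steep, all the actions stay almost constant for a time which is exponentially long in a power of $1/\eps$ \cite{Nek77,GCB}.

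The constants in these theorems depend on the analyticity width of the action-angle variables and on the amount of non-degeneracy of $h$. Both deteriorate near a singular leaf. An exhaustion by compact sets of regular leaves shows that the region which is left out shrinks as $\eps\to0$, but it gives no rate.

More is known for special singularities. Kolmogorov's condition has been established near hyperbolic and focus-focus leaves \cite{Kn,Zu96,Zu07}, and KAM tori near the latter are studied in \cite{Ri}. Nekhoroshev's theory has been extended to elliptic equilibria \cite{FGB,Ni98,Po99,BFN}. The closest work to ours is the singular KAM theory of Biasco and Chierchia \cite{BC} (see also \cite{BBCZ}). They construct tori very close to the separatrices of systems with one effective degree of freedom and a Morse potential. Their proof rests on the representation $a(z)+b(z)z\log z$ of the action near a critical energy, from which the twist is estimated.

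No such formula is available for a general singular leaf. To our knowledge, the following problem was open: \emph{do KAM and Nekhoroshev theory hold with power-law estimates for analytic integrable systems with arbitrary singularities?}

\subsection{Power laws for arbitrary singularities}

The answer is affirmative. We state it here informally, for a compact analytic manifold $M$. Precise and more general versions are given in section \ref{results}.

\begin{thm}
If $H_0$ satisfies R\"ussmann's condition, the points of $M$ which do not lie on an invariant torus of $H$ form a set of measure at most $\eps^c$.
\end{thm}

\begin{thm}
Along any solution of $H$ starting at distance at least $\eps^b$ from the singular and the non-steep leaves, $F$ varies by at most $\eps^a$ for $|t|\le\exp(\eps^{-a})$.
\end{thm}

The power law also has a qualitative consequence. Near a possibly degenerate equilibrium which is isolated in its fibre, invariant tori have density one for every analytic Hamiltonian sharing a suitable \emph{finite} jet with $H_0$ (Corollary A1).

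\subsection{Informal presentation of the proofs}

\subsubsection{A \L ojasiewicz inequality with logarithms}

Actions are integrals over subanalytic cycles. Hence they are built from subanalytic functions and their logarithms. For such functions the usual \L ojasiewicz inequality is false. For example,
\begin{equation}\label{example}
g(x,y)=x^2+\Big(y-\frac1{\log(1/x)}\Big)^2
\end{equation}
is continuous on $[0,1/2]^2$ and vanishes only at the origin, but it is flat along the curve $x=e^{-1/y}$. This is not an artificial difficulty: $1/\log(1/x)$ is the size of the frequency of a pendulum at distance $x$ from its separatrix.

We show that the inequality is restored if the Lipschitz constant is taken into account. At a scale $t$ where $g$ is $t^{-1}$-Lipschitz, a point with $|g|\le t^N$ is $t$-close to a true zero (Theorem D). Indeed, a counterexample would be a point whose coordinates are transseries in $t$, and erasing their flat terms produces an exact zero.

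\subsubsection{From exact to quantitative non-degeneracy}

For analytic functions, steepness amounts to the absence of curves of critical points on affine subspaces \cite{Il,Ni06}. By o-minimality, the number of isolated critical points is bounded by some integer $m$, uniformly up to the singular leaves. If the gradient of a restriction were extremely small along a path, Theorem D would move $m+1$ distant points of that path to exact critical points on one common affine subspace. This contradiction gives steepness with uniform indices, on a domain whose size is a power of the distance to the exceptional leaves. R\"ussmann's condition is treated in a similar way.

\subsubsection{Structure of the work}

Sections \ref{notations} and \ref{results} contain the definitions and the statements. Theorem D is proved in section \ref{trunc}. Section \ref{charts} constructs action-angle variables of polynomial size, and section \ref{nondeg} makes the non-degeneracy conditions quantitative. Theorems A, B and C are proved in sections \ref{proofA}, \ref{proofB} and \ref{proofC}. The appendices collect the quoted tools and an averaging lemma.

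\section{Main notations and definitions}\label{notations}

\subsection*{Norms}

The symbol $|\cdot|$ stands for the maximum norm of a vector, or for the supremum of a function on its domain. The orthogonal projection on a linear subspace $\Gamma\subset\R^n$ is $\pi_\Gamma$. For $D\subset\R^n$ we set
$$
D_{r,s}:=\{(I,\vartheta)\in\C^n\times(\C/2\pi\Z)^n:\ \dist(I,D)<r,\ |\im\vartheta|<s\}.
$$
Hamiltonians and changes of coordinates are always real at real points. The letter $C$ denotes constants which depend only on the fixed data and may change from line to line.

\subsection*{Sets}

The following data are fixed.
\begin{itemize}
\item A real-analytic symplectic manifold $(M,\Omega)$ of dimension $2n\ge4$, with its Liouville measure. By \cite{Gr} we regard $M$ as a closed analytic submanifold of a euclidean space. We write $B(z,r):=\{w\in M:|w-z|<r\}$.
\item A proper analytic map $F:M\to W$, with $W\subset\R^n$ open. We assume that $\{F_i,F_j\}=0$ and that the critical set of $F$ is nowhere dense.
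\item An analytic function $H_0$ on $M$ with $\{H_0,F_i\}=0$ for all $i$.
\item A set $\cK:=F^{-1}(W_0)$, with $W_0\subset W$ compact and semi-algebraic. If $M$ is compact, one can take $\cK=M$.
\item A bounded neighborhood $\cU$ of $\cK$ in the complexification of $M$. We take it so small that $\Omega$, $F$, $H_0$ are holomorphic, and $\Omega$ is non-degenerate, near its closure.
\end{itemize}
We denote by $L_z$ the leaf through $z$. It is \emph{regular} if it contains no critical point of $F$, and \emph{singular} otherwise. The union $\cR$ of the regular leaves is open. We set
$$
\cS:=M\setminus\cR,\qquad d(z):=\min\{1/2,\ \dist(z,\cS)\}.
$$
As $d\le1/2$, constants can be absorbed in powers of $d$.

\begin{defn}
A \emph{KAM torus} is an analytic, Lagrangian, invariant torus on which the flow is analytically conjugated to a linear flow with Diophantine frequency.
\end{defn}

\begin{defn}
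$H_0$ satisfies \emph{R\"ussmann's condition} if, in any action-angle chart and for any $v\in\R^n\setminus\{0\}$, the function $v\cdot\nabla h$ vanishes identically on no open set.
\end{defn}

\begin{defn}\label{steep}
A regular leaf is \emph{steep} if, in some action-angle chart around it, the restriction of $h$ to any affine subspace of $\R^n$, including $\R^n$ itself, has only isolated critical points. We denote by $\cE\supset\cS$ the closed set formed by the singular and the non-steep leaves.
\end{defn}

\begin{rmk}
Where $\nabla h\ne0$, this is equivalent to Nekhoroshev's definition \cite{Ni06}. We also allow isolated critical points of $h$. If all regular leaves are steep, then $h$ is constant on no segment, so that R\"ussmann's condition holds.
\end{rmk}

\subsection*{Notations of subanalytic geometry}

\emph{Subanalytic} means globally subanalytic, and \emph{definable} means definable in the o-minimal structure $\R_{\rm an,exp}$ (see \cite{DM}). A function is \emph{constructible} if it is a finite sum of finite products of subanalytic functions and of logarithms of positive subanalytic functions. A map is \emph{log-analytic} if it is a finite composition of subanalytic maps and of the logarithm, the latter being extended by zero on $(-\infty,0]$. Constructible functions are log-analytic, and log-analytic maps are definable.

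\section{Main results}\label{results}

In Theorems A and B and in Corollaries B1 and B2, we consider $H=H_0+f$, where $f$ is any holomorphic function on $\cU$ with $|f|\le\eps$. The constants depend on the data of section \ref{notations}, and not on $f$.

\subsection{Measure of the invariant tori}

\begin{thm*}[\bf A]
Suppose that $H_0$ satisfies R\"ussmann's condition. There exist $c,\eps_0>0$ such that, for $\eps\le\eps_0$, the KAM tori of $H$ cover $\cK$ up to a set of measure at most $\eps^c$.
\end{thm*}

\begin{cor*}[\bf A1]
Suppose that $H_0$ satisfies R\"ussmann's condition and that $z_0$ is an isolated point of its fibre. There exists an integer $\ell$ with the following property. For any analytic germ $H=H_0+O(|z-z_0|^\ell)$, the KAM tori of $H$ cover $B(z_0,\varrho)$ up to a set of relative measure $O(\varrho)$ as $\varrho\to0$.
\end{cor*}

\subsection{Long time stability}

\begin{thm*}[\bf B]
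There exist $a>b>0$ and $\eps_0>0$ such that, for $\eps\le\eps_0$, any solution $z(t)$ of $H$ with $z(0)\in\cK$ and $\dist(z(0),\cE)\ge\eps^b$ satisfies
$$
\dist\big(z(t),L_{z(0)}\big)\le\eps^a,\qquad |F(z(t))-F(z(0))|\le\eps^a\qquad\text{for }|t|\le\exp(\eps^{-a}).
$$
\end{thm*}

In the next two statements, $\eps$ is small and $z(t)$ is any solution of $H$ which stays in $\cK$ during a time interval $J$ of length at most $\exp(\eps^{-a})$.

\begin{cor*}[\bf B1]
If $\diam F(z(J))>2\eps^a$, then $\dist(z(t),\cE)<\eps^b$ for all $t\in J$.
\end{cor*}

\begin{cor*}[\bf B2]
Suppose that $\cE=\cS$, and that $F$ takes finitely many values on each of the sets $\cS\cap\cK\cap\{H_0=e\}$. Then there exists $b'>0$ such that $\diam F(z(J))\le\eps^{b'}$, with no restriction on the initial condition.
\end{cor*}

For $n=2$ and $F_1=H_0$, the finiteness assumption only asks that the set of critical values of $F$ contain no segment of constant energy. The assumption $\cE=\cS$ is generic, whatever the singularities of $F$ are:

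\begin{thm*}[\bf C]
Let $r\ge\lfloor n^2/4\rfloor+n+2$. For Lebesgue-almost every polynomial $P$ of degree at most $r$ in $n$ variables, all the regular leaves are steep for $H_0+P\circ F$.
\end{thm*}

Some comments on the scope of these results are in order.
\begin{enumerate}
\item The exponents depend on the system, and the proof does not compute them. In the special situations of \cite{BC,FGB,Ni98,Po99}, those works give much sharper estimates.
\item A neighborhood of $\cS$ has to be excluded in Theorem B in general. Along hyperbolic singular leaves, a drift of order one can take place in time $O(\eps^{-1}\log(1/\eps))$ \cite{BBB}. Corollary B1 says that fast drift is confined to a polynomially thin neighborhood of $\cE$. We do not claim that it occurs along every part of $\cE$.
\end{enumerate}

\subsection{Approximate zeros of log-analytic maps}

\begin{thm*}[\bf D]
Let $X\subset\R^p$ be compact and subanalytic, and let $g:X\to\R^q$ be log-analytic, not necessarily continuous. There exists $N$ with the following property. Suppose that $x\in X$ and $0<t\le1/2$ satisfy
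\begin{equation}\label{lip}
|g(x')-g(x)|\le t^{-1}|x'-x|\qquad\text{for all }x'\in X\text{ with }|x'-x|<t,
\end{equation}
and that $|g(x)|\le t^N$. Then $g$ has a zero $x'\in X$ with $|x'-x|<t$.
\end{thm*}

By \eqref{example}, condition \eqref{lip} cannot be replaced by continuity.

\section{Truncation of transseries and proof of Theorem D}\label{trunc}

We use the field $\LE$ of logarithmic-exponential series of van den Dries, Macintyre and Marker \cite{DMM97,DMM01}. The idea of studying definable functions through truncation in this field is theirs. We need the following facts from those works.
\begin{enumerate}
\item $\LE$ is a directed union of Hahn fields. Its elements are formal sums $\sum a_\fm\fm$ with real coefficients, whose supports are reverse well-ordered subsets of a divisible ordered group $G$ of monomials. In particular, a subseries of an element of $\LE$ belongs to $\LE$.
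\item Restricted analytic functions act by Taylor expansion. The inverse, the roots and the logarithm of $a\fm(1+\eta)$, with $a>0$ real and $\eta$ infinitesimal, are computed from those of $a$ and $\fm$ and from the usual power series in $\eta$.
\item For $\fm\in G$, all the monomials of the series $\log\fm$ are larger than $1$.
\item $\LE$ is an elementary extension of $\R_{\rm an,exp}$.
\end{enumerate}
Fix a monomial $\bt<1$, and call $y\in\LE$ \emph{flat} if $|y|\le\bt^N$ for every integer $N$. Set
$$
G_0:=\{\fm\in G:\ \bt^N<\fm<\bt^{-N}\text{ for some integer }N\},
$$
and let $\LE_0$ be the set of series whose support is contained in $G_0$.

\begin{lemma}\label{lift}
\begin{enumerate}
\item[(i)] The only flat element of $\LE_0$ is zero.
\item[(ii)] Any element of $\LE$ which is bounded by a real number is the sum of an element of $\LE_0$ and of a flat one.
\item[(iii)] A log-analytic map sends points with coordinates in $\LE_0$ to points with coordinates in $\LE_0$.
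\end{enumerate}
\end{lemma}

\begin{proof}
The leading monomial of a non-zero element of $\LE_0$ lies in $G_0$, which gives (i). For (ii), keep the terms of the series whose monomials lie in $G_0$. Since the series is bounded, the remaining monomials are smaller than all powers of $\bt$.

As for (iii), $G_0$ is a divisible subgroup of $G$. By fact 2, $\LE_0$ is a field containing $\R$, closed under roots of positive elements and under restricted analytic functions. By (T6) of appendix \ref{tools}, it is closed under all subanalytic functions. If $\fm\in G_0$, then
$$
|\log\fm|\le N\log(1/\bt)<\bt^{-1}.
$$
By fact 3, all the monomials of $\log\fm$ lie between $1$ and $\bt^{-1}$, so that $\log\fm\in\LE_0$. By fact 2 again, $\LE_0$ is closed under the logarithm.
\end{proof}

\begin{proof}[Proof of Theorem D]
Let $X_t$ be the set of those $x\in X$ which satisfy \eqref{lip} and have no zero of $g$ at distance less than $t$. The function
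$$
\mu(t):=\inf\big(\{1\}\cup\{|g(x)|:x\in X_t\}\big)
$$
is definable and non-decreasing. It is enough to find $N$ such that $\mu(t)>t^N$ for all small $t$. By monotonicity, a larger $N$ then works on $(0,1/2]$.

Suppose that there is no such $N$. By o-minimality, for each $N$ we have $\mu(t)\le t^N$ for all small $t$. By fact 4, $\mu(\bt)$ is flat, and there is a point $x\in\LE^p$ of $X_\bt$ with $|g(x)|<\mu(\bt)+e^{-1/\bt}$. Hence $g(x)$ is flat.

By Lemma \ref{lift}, there exists $x'\in\LE_0^p$ such that $x'-x$ is flat. The element $\dist(x',X)$ is flat and belongs to $\LE_0$, so it vanishes and $x'\in X$. By \eqref{lip}, $g(x')$ is flat. Its components belong to $\LE_0$, whence $g(x')=0$. This contradicts $x\in X_\bt$.
\end{proof}

\section{Action-angle variables and their properties}\label{charts}

Let $X_i$ be the Hamiltonian vector field of $F_i$, and let $\varphi^u$, $u\in\R^n$, be the joint flow. We recall from the Liouville--Arnol'd Theorem (see \cite{Du}) that the periods $\{u:\varphi^uz=z\}$ form a lattice, which depends analytically on $z\in\cR$. If the columns of a matrix $T$ form a continuous local basis of this lattice, then $T^\top dF/2\pi$ is closed, and its primitives are action variables.

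Choose a compact semi-algebraic neighborhood $W_1$ of $W_0$ such that $\cK':=F^{-1}(W_1)\subset\cU$. Set $\cR':=\cR\cap F^{-1}(\operatorname{int}W_1)$.

\subsection{Algebraic properties}

\begin{lemma}\label{actions}
The intersection of $\cS$ with any ball is subanalytic, of dimension less than $2n$. Moreover, $\cR'$ is covered by finitely many open subanalytic sets $V$, each carrying a continuous basis of periods $T$ and a primitive $A:V\to\R^n$ of $T^\top dF/2\pi$, with the following properties.
\begin{enumerate}
\item[(i)] Let $h^\beta:V\to\R$ denote the derivative $\partial^\beta h$, computed in the action variables $A$. Then $A$ and all the functions $h^\beta$ are log-analytic.
\item[(ii)] There exists $N$ such that, for any $z\in\cK\cap\cR$, the least singular value of $dF$ is at least $d(z)^N$ along $L_z$, and one of the sets $V$ satisfies
$$
B(z,d(z)^N)\subset V,\qquad |T(z)|\le d(z)^{-N}.
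$$
\end{enumerate}
\end{lemma}

We write $\omega:V\to\R^n$ for the frequency, that is the vector of the $h^\beta$ of order one.

\begin{proof}
{\it Step 1.} Apply Hardt's theorem (T3) to $F:\cK'\to W_1$, compatibly with the critical set. Then $\cK'$ splits into finitely many pieces. Each piece is subanalytically homeomorphic to a product $Z\times Y$, in such a way that $F$ is the projection on $Z$ and the sets $\{y\}\times Y$ are leaves, either all regular or all singular.

Hence $\cS\cap\cK'$ is subanalytic. So is the function $\kappa(z)$, defined as the minimum over $L_z$ of the least singular value of $dF$. The same argument applies over any compact semi-algebraic subset of $W$. The critical set is null, and so is the set of critical values by Sard's theorem. Therefore $\cS$ is null, which gives the bound on its dimension.

{\it Step 2.} On $\cR'$, let $\theta$ be the $\R^n$-valued one-form which satisfies $\theta(X_i)=e_i$ and vanishes on the vectors orthogonal to the leaves. Let $Y_i$ be the vector field orthogonal to the leaves with $dF(Y_i)=e_i$. These objects are analytic and subanalytic, and $|\theta|\le C/\kappa$.

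In a regular piece $Z\times Y$, choose subanalytic loops forming a basis of $H_1(Y,\Z)$. They give continuous subanalytic families of loops $\gamma_j(y)$, of bounded length by (T4). The vectors
$$
\tau_j(y):=\oint_{\gamma_j(y)}\theta
$$
form a continuous basis of periods, and $|\tau_j|\le C/\kappa$. The flows of the $Y_i$ send leaves to leaves. Hence the derivatives of a period with respect to the values of $F$ are obtained by integrating iterated Lie derivatives of $\theta$ along the $Y_i$. By (T5), the periods and all these derivatives are constructible on the piece.

{\it Step 3.} Triangulate $\cK'$ compatibly with $\cR'$, and let the sets $V$ be the open stars of the open simplices contained in $\cR'$. Each $V$ is open, is contained in $\cR'$, and has a subanalytic contraction to a point. So it carries a continuous basis $T$.

The intersection of $V$ with a piece has finitely many connected components. On each of them, $T$ differs from $(\tau_j)$ by a constant integer matrix. Thus $T$ and its derivatives with respect to $F$ are constructible on $V$, and $|T|\le C/\kappa$. Integrating $T^\top dF/2\pi$ along the paths of the contraction, we get a primitive $A$, which is constructible by (T5).

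Locally, $H_0$ is a function of $y=F$. Its derivatives are obtained by applying the $Y_i$, so they are subanalytic. Since $\partial_I=2\pi T^{-1}\partial_y$, each $h^\beta$ is a constructible function divided by a power of $\det T$. This proves (i).

Finally, let $u$ be a positive, continuous, subanalytic function on $\cK\cap\cR$. Its infimum on $\cK\cap\{d\ge t\}$ is positive and subanalytic in $t$, so that $u\ge d^N$ for some $N$ by (T2). Applying this to $\kappa$ and to $\max_V\min\{1,\dist(z,M\setminus V)\}$ gives (ii).
\end{proof}

\subsection{Analytic properties}

\begin{prop}\label{chart}
There exists $N_0$ with the following property. For any $z\in\cK\cap\cR$ there are a set $V$ as above and an action-angle chart $\Phi_z$, with $\Phi_z(0,0)=z$, such that for all $0<\rho\le d(z)^{N_0}$:
\begin{enumerate}
\item[(i)] $\Phi_z$ is holomorphic and $\rho^{-1}$-Lipschitz on $\{0\}_{\rho,\rho}$, with values in $\cU$;
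\item[(ii)] $B(z,\rho)\subset V$, and $A$ is $\rho^{-1}$-Lipschitz on this ball;
\item[(iii)] any $w\in B(z,\rho^2)$ lies on the torus $\Phi_z(\{A(w)-A(z)\}\times\T^n)$.
\end{enumerate}
\end{prop}

We set $h_z:=H_0\circ\Phi_z$. Then $|h_z|\le C$, and by (iii)
\begin{equation}\label{same}
h^\beta(w)=\partial^\beta h_z\big(A(w)-A(z)\big)\qquad\text{for }w\in B(z,\rho^2).
\end{equation}

\begin{proof}
We call a quantity \emph{controlled} if it lies between two fixed powers of $d(z)$. The periods may be as large as $d(z)^{-N}$, so that Gronwall's lemma would only give exponentially small domains. We use instead the fact that, in charts adapted to the flow, the errors simply add up. Take $V$ as in Lemma \ref{actions}(ii).

{\it Step 1.} Let $w\in L_z$. By Lemma \ref{actions}(ii) and (T7), there is a holomorphic section $\sigma_w$, on a ball of controlled radius, with $\sigma_w(0)=w$ and $F(\sigma_w(y))=F(z)+y$. By Poincar\'e's lemma, $\sigma_w^*\Omega=d(b\cdot dy)$, where $b(0)=0$ and $b$ has a controlled bound. Replacing $\sigma_w(y)$ by $\varphi^{\pm b(y)}\sigma_w(y)$, with the appropriate sign and on a smaller controlled ball, we make the section Lagrangian. Set
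$$
\chi_w(y,u):=\varphi^u\sigma_w(y).
$$
By (T7), there is a controlled $\rho_1<1$, independent of $w$, such that $\chi_w$ is injective on $\{|y|,|u|<\rho_1\}$. Its image lies in $\cU$ and contains a complex ball of controlled radius around $w$. Both $\chi_w$ and its inverse have controlled Lipschitz bounds.

{\it Step 2.} Let $u\in\R^n$ satisfy $|u|\le Cd(z)^{-N}$. Choose a controlled integer $m>|u|/\rho_1$ and set $w_i:=\varphi^{iu/m}z$. There is a controlled $\rho_2$ such that, for complex $|y|<\rho_2$,
$$
\chi_{w_i}(y,u/m)=\chi_{w_{i+1}}(y,\eta_i(y)),
$$
where $\eta_i$ is holomorphic, $|\eta_i|<1$ and $\eta_i(0)=0$. By Schwarz's lemma, $|\eta_i(y)|\le|y|/\rho_2$. Since the flows commute, for real and small $y,u'$ we obtain
\begin{equation}\label{add}
\varphi^{u+u'}\sigma_z(y)=\chi_{w_m}\Big(y,\ u'+\sum_{i<m}\eta_i(y)\Big).
\end{equation}
The right-hand side is holomorphic, with values in $\cU$, for $|u'|<\rho_1/2$ and $|y|<\rho_1\rho_2/2m$. These local extensions agree by the identity theorem. Therefore $(y,u)\mapsto\varphi^u\sigma_z(y)$ extends to a complex neighborhood of controlled width of $\{0\}\times\{u\in\R^n:|u|\le Cd(z)^{-N}\}$.

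{\it Step 3.} If $u$ is a column of $T(z)$, then $w_m=z$. By \eqref{add} and by continuity, $u-\sum\eta_i(y)$ is the corresponding column of $T_y:=T(\sigma_z(y))$. So $T_y$ is holomorphic, with a controlled bound, on a ball of controlled radius.

As $\chi_z$ is injective, no non-zero period of $z$ is shorter than $\rho_1$. Hence $|\det T_0|\ge\rho_1^n$. The map $\mathsf a(y):=A(\sigma_z(y))-A(z)$ has differential $T_y^\top/2\pi$, so by (T7) it is invertible on a controlled ball. As in the Liouville--Arnol'd Theorem, the formula
$$
\Phi_z(I,\vartheta):=\varphi^{T_y\vartheta/2\pi}\sigma_z(y),\qquad y=\mathsf a^{-1}(I),
$$
defines an action-angle chart. Step 2 and Cauchy's estimates give (i).

Finally, a real point $w$ in a small controlled ball around $z$ equals $\chi_z(y,u)$, with $y=F(w)-F(z)$ and $u$ real and small. Thus $A(w)=A(z)+\mathsf a(F(w)-F(z))$, which gives (ii) and (iii).
\end{proof}

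\section{Quantitative non-degeneracy}\label{nondeg}

In this section $t>0$ is sufficiently small and $\rho:=t^{N_0}$. The functions $A$ and $h^\beta$ are extended by zero from $V$ to $\cK'$, and they remain log-analytic. Since there are finitely many sets $V$, it suffices to find the exponents for each of them.

\subsection{R\"ussmann's condition}

\begin{prop}\label{qruss}
Under R\"ussmann's condition, there exist an integer $\nu\ge1$ and a constant $C_1\ge3$ such that, for $z\in\cK$ with $d(z)\ge t$,
$$
\max_{\beta_1+\dots+\beta_n\le\nu}|v\cdot\partial^\beta\nabla h_z(I)|\ge\rho^{C_1}\qquad\text{for all real }|I|\le2\rho^{C_1},\ |v|=1.
$$
\end{prop}

\begin{proof}
For $w\in V$ and $|v|=1$, the analytic function $v\cdot\omega$ has a finite order of vanishing at $w$. This order is the supremum of the real numbers $\lambda$ such that $|v\cdot\omega(w')|\le|w'-w|^\lambda$ for all $w'\neq w$ near $w$. Hence it is a definable function of $(w,v)$ with integer values. By (T1), it is bounded by some $\nu\ge1$.

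As $A$ is a submersion, it follows that the log-analytic map
$$
g(w,v):=\Big(\sum_iv_i\,h^{\beta+e_i}(w)\Big)_{\beta_1+\dots+\beta_n\le\nu},\qquad (w,v)\in\cK'\times\{|v|=1\},
$$
has no zero with $w\in V$. By Proposition \ref{chart}, \eqref{same} and Cauchy's estimates, $g$ is $\rho^{-C}$-Lipschitz on the ball of radius $\rho^C$ around $(z,v)$, for some $C\ge3$. Theorem D yields $|g(z,v)|>\rho^{CN}$. This is the required bound at $I=0$. By Cauchy's estimates, it extends to $|I|\le2\rho^{C_1}$ if $C_1$ is large.
\end{proof}

\subsection{Steepness}

\begin{prop}\label{qsteep}
There exists $\alpha\ge1$ with the following property. If $z\in\cK$ and $\dist(z,\cE)\ge t$, then $h=h_z$ and $\delta=\rho^4$ satisfy:
\begin{enumerate}
\item[{\rm(S)}] for any linear subspace $\Gamma\neq\{0\}$, any path in $[-\delta,\delta]^n$ which lies in a translate of $\Gamma$ and has diameter $\xi>0$ contains a point where $|\pi_\Gamma\nabla h|\ge\xi^\alpha$.
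\end{enumerate}
\end{prop}

\begin{proof}
{\it Step 1.} Let $\mathcal G$ be the compact algebraic set of the non-zero orthogonal projectors of $\R^n$. For $P\in\mathcal G$ and $p\in\R^n$, the sets
$$
Z(z,\rho,P,p):=\{A(w):\ w\in V\cap B(z,\rho),\ P\omega(w)=0,\ (1-P)A(w)=p\}
$$
form a definable family. By (T1), there is an integer $m\ge1$ such that each countable member of the family has at most $m$ points.

Under our hypothesis, all the points of $B(z,\rho)$ lie on steep leaves. Near each of them, the two equations above describe the critical points of the restriction of $h$ to an affine subspace. These are isolated. Hence $Z(z,\rho,P,p)$ is countable, and it has at most $m$ points for all $P$ and $p$.

{\it Step 2.} On $X:=\mathcal G\times(\cK')^{m+1}$, consider the log-analytic map
$$
g(P,w_0,\dots,w_m):=\Big(P\omega(w_i),\ (1-P)\big(A(w_i)-A(w_0)\big)\Big)_{0\le i\le m}.
$$
Let $N\ge1$ be its exponent in Theorem D, and set $\alpha:=3N$.

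Suppose that $|\pi_\Gamma\nabla h_z|<\xi^\alpha$ along a path as in (S). By continuity, the path contains points $I_0,\dots,I_m$ at mutual distances at least $\xi/m$. The points $w_i:=\Phi_z(I_i,0)$ satisfy $|w_i-z|\le\rho^3$ and $A(w_i)=A(z)+I_i$. So, at $x:=(\pi_\Gamma,w_0,\dots,w_m)$, we have $|g(x)|<\xi^{3N}$.

Recall that $\xi\le2\rho^4$. By \eqref{same} and Cauchy's estimates, the Lipschitz constant of $g$ on the ball of radius $\xi^3$ around $x$ is at most $C\rho^{-3}\le\xi^{-3}$. Theorem D provides a zero $(P',w_0',\dots,w_m')$ of $g$ in this ball. Since
$$
|A(w_i')-A(w_i)|\le\xi^3/\rho<\xi/2m,
$$
the $m+1$ points $A(w_i')$ are distinct. All of them belong to $Z(z,\rho,P',(1-P')A(w_0'))$, in contradiction with Step 1.
\end{proof}

\section{Proof of Theorem A and of its Corollary}\label{proofA}

\subsection{A KAM theorem with polynomial threshold}

The following is a version of R\"ussmann's theorem \cite{Ru}. The scheme is the classical one. We give the proof because we need both the polynomial threshold and the measure estimate in phase space.

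\begin{prop}\label{kam}
Given $n$ and $\nu\ge1$, there exist $L,\delta_*>0$ with the following property. Let $\delta\le\delta_*$ and $2\delta\le s\le1$. Let $Q\subset\R^n$ be a closed cube of centre $I_*$ and half-side $\delta$. Suppose that $h(I)+f(I,\vartheta)$ is holomorphic on $\{I_*\}_{2\delta,s}$, and that
\begin{equation}\label{hyp}
|h|\le\delta^{-1},\qquad|f|\le\delta^L,\qquad \max_{\beta_1+\dots+\beta_n\le\nu}|v\cdot\partial^\beta\nabla h(I)|\ge\delta\quad(I\in Q,\ |v|=1).
\end{equation}
Then KAM tori cover $Q\times\T^n$ up to a set of relative measure $2\delta$.
\end{prop}

\begin{proof}
{\it Step 1.} Fix $v$ with $|v|=1$, and cut $Q$ into cubes of side comparable to $\delta^{\nu+5}$. By \eqref{hyp} and Cauchy's estimates, on each of them some derivative of $v\cdot\nabla h$ of order at most $\nu$, taken in one fixed direction, has modulus at least $\delta/C$. By (T8) and Fubini's theorem, the set $Q\cap\{|v\cdot\nabla h|\le\eta\}$ has measure at most $\delta^{-C}\eta^{1/\nu}$.

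Hence, if $B=B(n,\nu)$ is large, the resonant set
$$
\{I\in Q:\ |k\cdot\nabla h(I)|\le2\delta^B\text{ for some }k\in\Z^n,\ 0<|k|\le\delta^{-3}\}
$$
has relative measure at most $\delta/2$.

{\it Step 2.} Tile $Q$ by cubes of half-side $\delta_+:=\delta/\lceil\delta^{-B-7}\rceil$, and discard those contained in the resonant set. Let $Q'$ be a remaining cube, with centre $I'$. For complex $|I-I'|<4\delta_+$ and $0<|k|\le\delta^{-3}$, we have
\begin{equation}\label{div}
|k\cdot\nabla h(I)|\ge2\delta^B-C\delta^{-6}\delta_+\ge\delta^B .
\end{equation}
If $L$ is large, Lemma \ref{aver} applies with $\Gamma=\{0\}$ and $\lambda=\delta_+$. It gives a symplectic map $\Psi$ on $\{I'\}_{3\delta_+,s-\delta}$ such that $(h+f)\circ\Psi=h_+(I)+f_+$, with
$$
|\Psi-{\rm id}|\le\delta_+^{\nu+3},\qquad |h_+-h|\le\delta_+^{\nu+3},\qquad|f_+|\le e^{-1/\delta}\le\delta_+^L.
$$
By Cauchy's estimates, $h_++f_+$ satisfies the hypotheses of the proposition for $(Q',\delta_+,s-\delta)$. Moreover, $\Psi(Q'\times\T^n)$ covers $Q'\times\T^n$ up to relative measure $C\delta_+^2$. So the union of these images covers $Q\times\T^n$ up to relative measure $\delta$.

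{\it Step 3.} We iterate, with $\delta_0=\delta$, $\delta_{j+1}=(\delta_j)_+$, $s_0=s$ and $s_{j+1}=s_j-\delta_j$. All the maps preserve the volume, and each cube has finitely many successors. Hence, outside of a set of relative measure $\sum\delta_j\le2\delta$, each $x\in Q\times\T^n$ admits an infinite nested sequence of cubes $Q_j$, with centres $I_j'$ and associated maps $\Psi_j$, such that
$$
x\in\Psi^j(Q_j\times\T^n),\qquad\Psi^j:=\Psi_1\circ\dots\circ\Psi_j .
$$
The map $\Psi_j$ sends $\mathcal D_j:=\{I_j'\}_{2\delta_j,s_{j+1}}$ into $\mathcal D_{j-1}$, and $|D\Psi_j-1|\le C\delta_j^2$ there. So $D\Psi^j$ is uniformly close to the identity on $\mathcal D_j$.

Let $I_\infty$ be the common point of the cubes $Q_j$. The Lagrangian embeddings $E_j:=\Psi^j(I_\infty,\cdot)$ converge uniformly on $|\im\vartheta|<\delta/2$ to an analytic Lagrangian embedding $E$, whose image contains $x$. The vectors $\omega_j:=\nabla h_j(I_\infty)$ converge to some $\omega_\infty$, with $|\omega_\infty-\omega_j|\le\delta_{j+1}$. The Hamiltonian vector field of $h+f$ at $E_j(\vartheta)$ equals $DE_j(\vartheta)\omega_j+o(1)$. Thus $E(\T^n)$ is invariant and carries the linear flow of frequency $\omega_\infty$.

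Finally, given $k\ne0$, take the first $j$ with $|k|\le\delta_j^{-3}$. By \eqref{div}, $|k\cdot\omega_\infty|\ge\delta_j^B/2$. If $j\ge1$, then $\delta_j\ge\delta_{j-1}^{B+9}\ge|k|^{-B-9}$. Hence $\omega_\infty$ is Diophantine.
\end{proof}

\subsection{The global estimate}

\begin{prop}\label{global}
Under R\"ussmann's condition, there exists $N_1$ such that the following holds for small $t$ and any $Y\subset\cK$. Suppose that $f$ is holomorphic and $|f|\le t^{N_1}$ on the complex $t$-neighborhood of the union of the leaves meeting $Y$. Then the KAM tori of $H_0+f$ cover $Y$ up to a set of measure $Ct$.
\end{prop}

\begin{proof}
By Lemma \ref{actions} and (T4), the set $\cK\cap\{d<t\}$ has measure at most $Ct$. Let $\rho=t^{N_0}$. We cover $Y\cap\{d\ge t\}$ by at most $\rho^{-C_2}$ balls $B(z,\rho^{C_1+1})$ centred in it, where $C_2$ is a constant. By Proposition \ref{chart}, each of them lies in $\Phi_z(\{|I|\le\rho^{C_1}\}\times\T^n)$.

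Set $\delta:=\rho^{C_1+C_2+2}$, and define $N_1$ by $t^{N_1}=\delta^L$. Cover $\{|I|\le\rho^{C_1}\}$ by non-overlapping cubes of half-side $\delta$, contained in $\{|I|\le2\rho^{C_1}\}$. The chart $\Phi_z$ sends the corresponding complex domains, with $s=2\delta$, into the $t$-neighborhood of $L_z$. By Proposition \ref{qruss}, Proposition \ref{kam} applies to each cube. The total measure left out in all the charts is at most $C\rho^{-C_2}\delta\le t$.
\end{proof}

\begin{proof}[Proof of Theorem A]
Apply Proposition \ref{global} with $Y=\cK$ and $t=\eps^{1/N_1}$, and take $c=1/(2N_1)$.
\end{proof}

\begin{proof}[Proof of Corollary A1]
Take for $W_0$ a neighborhood of $F(z_0)$. On a small closed ball around $z_0$, the classical \L ojasiewicz inequality gives
$$
|w-z_0|\le C|F(w)-F(z_0)|^q
$$
for some $0<q\le1$. For small $\varrho$, a leaf meeting $Y:=B(z_0,\varrho)$ cannot reach the boundary of that ball. Hence it lies in $B(z_0,C\varrho^q)$.

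Set $t:=\varrho^{2n+1}$. On the complex $t$-neighborhood of these leaves, $H-H_0=O(\varrho^{q\ell})$. If $q\ell>(2n+1)N_1$, Proposition \ref{global} applies for small $\varrho$. It leaves out a set of measure $O(\varrho^{2n+1})$.
\end{proof}

\section{Proof of Theorem B and of its Corollaries}\label{proofB}

\subsection{Proof of Theorem B}

The next statement is Nekhoroshev's theorem \cite{Nek77} with a polynomial threshold. Its proof is his trapping argument, written as an induction on the multiplicity of the resonances.

\begin{prop}\label{nekho}
Given $n$ and $\alpha$, there exist $L,\delta_*>0$ with the following property. Let $\delta\le\delta_*$, and let $h(I)+f(I,\vartheta)$ be holomorphic on $\{0\}_{2\delta,2\delta}$, with $|h|\le\delta^{-1}$ and $|f|\le\delta^L$. If $h$ satisfies {\rm(S)}, then any solution with $I(0)=0$ satisfies $|I(t)|\le\delta^2$ for $|t|\le e^{1/\delta}$.
\end{prop}

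\begin{proof}
For a large $B=B(n,\alpha)$, set
$$
r_n:=\delta^2,\qquad r_{m-1}:=r_m^B\quad(1\le m\le n),\qquad\lambda:=r_0^2.
$$
We consider compact time intervals $J$, of length at most $e^{1/\delta}$, on which $|I|\le\delta/2$. Let $\Gamma(J)$ be the linear span of those $k\in\Z^n$, $|k|\le\delta^{-3}$, such that $|k\cdot\nabla h(I(t))|\le r_0$ for some $t\in J$.

{\it Step 1.} We claim that
\begin{equation}\label{plane}
|(1-\pi_{\Gamma(J)})(I(t)-I(t'))|\le\lambda\qquad\text{for }t,t'\in J.
\end{equation}
Let $D:=I(J)$. For $k\notin\Gamma(J)$ with $|k|\le\delta^{-3}$, we have $|k\cdot\nabla h|\ge r_0-C\delta^{-6}\lambda\ge\lambda$ on $D_{3\lambda,2\delta}$. If $L$ is large, Lemma \ref{aver} applies, and the orbit lies in the image of $\Psi$ during $J$. In the new variables, the resonant part moves the actions only along $\Gamma(J)$. The remainder moves them by at most $\delta^{L-1}$ during $J$. Since $|\Psi-{\rm id}|\le\delta^{L/2}$, estimate \eqref{plane} follows.

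{\it Step 2.} We prove by induction on $m$ that $\dim\Gamma(J)\le m$ implies $\diam I(J)<r_m$. For $m=0$, this follows from \eqref{plane}.

Suppose that $\Gamma:=\Gamma(J)$ has dimension $m\ge1$ and that $\diam I(J)\ge r_m$. Project the path $I(J)$ on a translate of $\Gamma$ through one of its points. By \eqref{plane}, the projection lies in $[-\delta,\delta]^n$ and has diameter at least $r_m/2$. By (S), there exists $t_*\in J$ such that
\begin{equation}\label{lower}
|\pi_\Gamma\nabla h(I(t_*))|\ge(r_m/2)^\alpha-C\delta^{-3}\lambda .
\end{equation}
Choose an interval $J'\subset J$ containing $t_*$, with $\diam I(J')=r_{m-1}$. By the inductive hypothesis, $\dim\Gamma(J')\ge m$, so that $\Gamma(J')=\Gamma$. Hence $\Gamma$ has a basis of integer vectors $k_i$, with $|k_i|\le\delta^{-3}$, satisfying
$$
|k_i\cdot\nabla h(I(t_*))|\le r_0+C\delta^{-6}r_{m-1}.
$$
Their Gram determinant is at least one. Cramer's rule gives $|\pi_\Gamma\nabla h(I(t_*))|\le\delta^{-C}r_{m-1}$, where $C$ depends only on $n$. For large $B$, this contradicts \eqref{lower}.

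For $m=n$, we get $\diam I(J)<\delta^2$. So the solution cannot reach $|I|=\delta/2$ for $|t|\le e^{1/\delta}$, and the statement follows.
\end{proof}

\begin{proof}[Proof of Theorem B]
Take $\alpha$ from Proposition \ref{qsteep} and $L$ from Proposition \ref{nekho}. Set $a:=1/L$ and $b:=a/(4N_0)$. Apply Proposition \ref{qsteep} at $z=z(0)$ with $t=\eps^b$, so that $\delta=\rho^4=\eps^a$ and $\eps=\delta^L$.

Then $H\circ\Phi_z$ satisfies the hypotheses of Proposition \ref{nekho}, and $|I|\le\delta^2$ for times up to $\exp(\eps^{-a})$. As $\Phi_z$ is $\rho^{-1}$-Lipschitz, both the distance to $L_z$ and the variation of $F$ are at most $C\delta^2/\rho\le\eps^a$.
\end{proof}

\subsection{Proof of the Corollaries}

Corollary B1 follows by applying Theorem B from any time $t\in J$ at which $\dist(z(t),\cE)\ge\eps^b$.

For Corollary B2, set
$$
Y(\eta,e):=\{w\in\cK:\ d(w)\le\eta,\ |H_0(w)-e|\le\eta\}.
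$$
Let $\psi(\eta)$ be the supremum, over all $e$, of the diameters of the connected components of $F(Y(\eta,e))$. By (T3), $\psi$ is subanalytic.

Moreover, $\psi(\eta)\to0$ as $\eta\to0$. Otherwise, a Hausdorff limit of such components would be a connected set of positive diameter inside one of the finite sets $F(\cS\cap\cK\cap\{H_0=e\})$. By (T2), $\psi(\eta)\le C\eta^q$ for some $q>0$.

By Corollary B1 and the conservation of $H$, either $\diam F(z(J))\le2\eps^a$, or $z(J)\subset Y(\eps^b,e)$ for some $e$. In the second case, $\diam F(z(J))\le C\eps^{bq}$. Any positive $b'<\min\{a,bq\}$ works. \qed

\section{Proof of Theorem C}\label{proofC}

We use the genericity of steepness, due to Nekhoroshev \cite{Nek73}, in the form proved by Barbieri \cite[Theorem A]{Ba}. Consider the space of $r$-jets without constant term of functions of $n+1$ variables. It contains a closed semi-algebraic set $\Sigma$, of codimension at least $r-1-\lfloor n^2/4\rfloor$, with the following property. If the gradient of an analytic function is non-zero at a point and its $r$-jet there lies outside of $\Sigma$, then the function is steep near that point in Nekhoroshev's sense. In particular, its restrictions to proper affine subspaces have only isolated critical points there \cite{Ni06}.

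Let $\Sigma'$ be the union of $\Sigma$ and of the jets with zero gradient. For our choice of $r$, its codimension is at least $n+1$.

Cover $\cR$ by countably many action-angle charts. In each of them $F=y(I)$, where $y$ is a local diffeomorphism. For a polynomial $\widetilde P$ of degree at most $r$ in $n+1$ variables, set
$$
\widetilde h(I,I_{n+1}):=h(I)+\widetilde P(y(I),I_{n+1}).
$$
The map sending $(I,\widetilde P)$ to the $r$-jet of $\widetilde h$ at $(I,0)$ is affine and onto in $\widetilde P$, so it is a submersion. Hence the preimage of $\Sigma'$ is a finite union of submanifolds of codimension at least $n+1$. Its projection on the space of polynomials is null.

Thus, for almost every $\widetilde P$ and in every chart, $\widetilde h$ is steep near each point of the hyperplane $I_{n+1}=0$. This hyperplane and its affine subspaces are proper subspaces of $\R^{n+1}$. Therefore $h+P\circ y$, with $P:=\widetilde P(\cdot,0)$, satisfies Definition \ref{steep}. Fubini's theorem concludes the proof. \qed

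\appendix

\section{Tools of subanalytic geometry and other auxiliary results}\label{tools}

\begin{enumerate}
\item[(T1)] A countable definable set is finite. The finite members of a definable family have bounded cardinality \cite{DM}.
\item[(T2)] A positive subanalytic function of $t>0$ is asymptotic to $ct^q$ as $t\to0$, for some $c>0$ and $q\in\mathbb Q$ \cite{DM}.
\item[(T3)] A compact subanalytic set has a subanalytic triangulation compatible with finitely many given subanalytic subsets. A continuous subanalytic map is subanalytically trivial, compatibly with such subsets, over each piece of a finite subanalytic partition of its target (Hardt's theorem). See \cite{DM}.
\item[(T4)] In a bounded subanalytic family of curves, the lengths are bounded. A bounded subanalytic set of dimension $k$ is covered by $O(t^{-k})$ balls of radius $t$ \cite{YC}.
\item[(T5)] If $g(x,s)$ is constructible and integrable in $s$ for each $x$, then $\int g(x,s)\,ds$ is constructible. This is due to Cluckers and Miller \cite{CM}, after the subanalytic case treated in \cite{CLR}.
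\item[(T6)] For any subanalytic function there are finitely many terms, built from real constants, field operations, roots and restricted analytic functions, such that at each point the function equals one of them \cite{DMM94}.
\item[(T7)] Let $\eta\le1/2$. Suppose that a holomorphic map from a ball of radius $\eta$ in $\C^k$ to $\C^k$ is bounded by $\eta^{-1}$, and that the inverse of its differential at the centre has norm at most $\eta^{-1}$. Then it is injective on the concentric ball of radius $\eta^C$, with $\eta^{-C}$-Lipschitz inverse. The image of that ball contains the ball of radius $\eta^{2C}$ around the image of the centre. Here $C=C(k)$. This follows from Cauchy's estimates and the contraction principle.
\item[(T8)] If $|u^{(j)}|\ge\beta$ on an interval, with $j\ge1$, then the set $\{|u|\le\eta\}$ has measure at most $C_j(\eta/\beta)^{1/j}$ (Pyartli's lemma, see \cite{Ru}).
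\end{enumerate}

\section{An averaging lemma}

The following is a crude form of the resonant normal form lemma \cite{Nek77,Po93}.

\begin{lemma}\label{aver}
There exist $L_0,\delta_*>0$, depending only on $n$, with the following property. Let $0<\lambda\le\delta\le\delta_*$, $r>\lambda$ and $s>\delta$, and let $\Gamma\subset\R^n$ be a linear subspace. Suppose that $h(I)+f$ is holomorphic on $D_{r,s}$, and that on this set
$$
|f|\le\eps\le\lambda^{L_0},\qquad|k\cdot\nabla h|\ge\lambda\quad\text{for }k\in\Z^n\setminus\Gamma,\ |k|\le\delta^{-3}.
$$
Then there is an injective symplectic map $\Psi:D_{r-\lambda,s-\delta}\to D_{r,s}$ such that $(h+f)\circ\Psi=h+g+f_*$, where $g$ has only harmonics in $\Gamma$, and
$$
|g|\le2\eps,\qquad|f_*|\le\eps e^{-1/\delta},\qquad|\Psi-{\rm id}|\le\sqrt\eps .
$$
\end{lemma}

By Brouwer's theorem, a real point whose closed $\sqrt\eps$-neighborhood lies in the domain of $\Psi$ is the image of a real point of that neighborhood.

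\begin{proof}
We make $m:=\lceil1/\delta\rceil$ steps, each of which reduces the two widths by $\lambda/m$ and $\delta/m$. Before step $j$, the Hamiltonian is $h+g_j+f_j$, where $g_j$ has harmonics in $\Gamma$, $|g_j|\le2\eps$ and $|f_j|\le3^{-j}\eps$. We start from $g_0=0$ and $f_0=f$.

Write $f_j=\bar f_j+f_j'+f_j''$. Here $\bar f_j$ collects the harmonics in $\Gamma$, and $f_j'$ collects the other harmonics with $|k|\le\delta^{-3}$. Being an average over a subtorus, $\bar f_j$ is bounded by $|f_j|$. On the reduced domain, the decay of the Fourier coefficients gives
$$
|f_j''|\le\delta^{-C}e^{-1/(4\delta)}|f_j|\le|f_j|/6.
$$
Solve $\{h,\chi\}=-f_j'$ term by term, so that $|\chi|,|f_j'|\le\lambda^{-C}|f_j|$. By Cauchy's estimates, for large $L_0$ the flow $\phi^u$ of $\chi$ is defined on the reduced domain for $0\le u\le1$. It moves points by at most $\lambda^{-C}|f_j|$. We have $(h+g_j+f_j)\circ\phi^1=h+g_{j+1}+f_{j+1}$, with $g_{j+1}:=g_j+\bar f_j$ and
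$$
f_{j+1}:=f_j''+\int_0^1\{g_j+f_j-(1-u)f_j',\ \chi\}\circ\phi^u\,du .
$$
The integral is bounded by $\lambda^{-C}\eps|f_j|\le|f_j|/6$. Hence $|f_{j+1}|\le|f_j|/3$ and $|g_{j+1}|\le\eps\sum_i3^{-i}\le2\eps$. The composition of the $m$ maps moves points by at most $\lambda^{-C}\eps\le\sqrt\eps$.
\end{proof}

\end{document}
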